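\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theoremN}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{examples}[lemma]{Examples}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}

\newcommand\bC{{\mathbb C}}
\newcommand\bG{{\mathbb G}}
\newcommand\bH{{\mathbb H}}
\newcommand\bM{{\mathbb M}}
\newcommand\bN{{\mathbb N}}
\newcommand\bR{{\mathbb R}}
\newcommand\bT{{\mathbb T}}
\newcommand\bU{{\mathbb U}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
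\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cH{{\mathcal H}}
\newcommand\cU{{\mathcal U}}
\newcommand\ess{\mathrm{ess}}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\sgn}{sgn}

\title{Type-I permanence along cocompact embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove Kallman's 1973 conjecture that a second-countable locally compact group $\bG$ is of type I as soon as one of its closed cocompact subgroups $\bH$ is. The result holds one representation at a time, with coefficients, and quantitatively. For any covariant representation of a separable $C^*$-dynamical system $(A,\bG)$, the $C^*$-algebra it generates has a liminal composition series no longer than that of the $C^*$-algebra generated by its restriction to $(A,\bH)$. In particular, liminality and postliminality both lift from twisted crossed products by $\bH$ to those by $\bG$, with no assumption of normality or of an invariant measure on $\bG/\bH$.

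  The underlying fact is that (post)liminality passes from a separable $C^*$-algebra to every $C^*$-algebra that is a quotient of one of its non-self-adjoint subalgebras. We derive this from a Jensen inequality on the primitive spectrum and a majorization of singular values. For groups, that majorization serves as a substitute for Harish-Chandra's subquotient theorem.
\end{abstract}

\noindent {\em Key words: locally compact group; type I; liminal; cocompact subgroup; crossed product; induced representation; Jensen measure; singular value; Capelli polynomial}

\vspace{.5cm}

\noindent{MSC 2020: 22D10; 22D25; 22D30; 46L05; 46L55; 47L55; 47B06}

\tableofcontents

\section*{Introduction}

A second-countable locally compact group is {\it of type I} when each of its unitary representations generates a type-I von Neumann algebra. Equivalently, its $C^*$-algebra is {\it postliminal}. This is exactly the condition under which the irreducible representations are classified by a standard Borel space; see \cite[Chapters 4 and 9]{dix}, \cite[Chapter 6]{ped} or \cite{bdh}.

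The property tends to be hard to verify, so one would like a group $\bG$ to inherit it from a large closed subgroup $\bH\le\bG$ that is easier to analyze. The following results are available.
\begin{itemize}
\item If $\bG/\bH$ carries an invariant probability measure and $\bH$ is of type I, then so is $\bG$ \cite[Theorem 1]{kal1}. This covers normal cocompact subgroups.
\item Chirvasitu extended the normal cocompact case to twisted crossed products, for liminality as well as postliminality \cite[Theorem 2.2]{chirv}.
\item If $\bG/\bH$ is merely compact and $\bH$ is of type I, the imprimitivity theorem shows that representations of $\bG$ induced from $\bH$ are of type I. Compare the results on regular representations in \cite{kal2,gk}.
\end{itemize}

Kallman conjectured that compactness of $\bG/\bH$ suffices for $\bG$ itself to be of type I \cite[Conjecture 1]{kal2}. The question comes up again in \cite[\S 2.1]{chirv}, and we know of no published solution. The missing case is the typical one: a minimal parabolic subgroup of a non-compact semisimple group, or the stabilizer of an end in the automorphism group of a regular tree, is cocompact but leaves no invariant measure on the quotient. Cocompact subgroups are moreover central to the structure theory of type-I groups proposed in \cite{ckm}.

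We prove the conjecture, together with its liminal counterpart (Corollary~\ref{cor:kal}).

\begin{theoremN}
  Let $\bH\le\bG$ be a closed cocompact subgroup of a second-countable locally compact group. If $\bH$ is of type I then so is $\bG$, and if $C^*(\bH)$ is liminal then so is $C^*(\bG)$. \qed
\end{theoremN}

This is a special case of a statement that assumes nothing about $\bH$ beyond cocompactness. Write $\ell(B)$ for the least ordinal length of a composition series of the $C^*$-algebra $B$ with liminal subquotients, and set $\ell(B)=\infty$ if there is no such series. Thus $B$ is liminal when $\ell(B)\le 1$ and postliminal when $\ell(B)\ne\infty$. Our main result is Theorem~\ref{th:main}:

\begin{theoremN}
  Let $\bH\le \bG$ be as above, and let $(\pi,u)$ be a covariant representation for an action of $\bG$ on a separable $C^*$-algebra $A$. Then
  \begin{equation*}
    \ell\big((\pi\rtimes u)(A\rtimes\bG)\big)\le \ell\big((\pi\rtimes u|_{\bH})(A\rtimes\bH)\big).
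  \end{equation*}
  In particular $\ell(A\rtimes\bG)\le\ell(A\rtimes\bH)$, and likewise for twisted crossed products. \qed
\end{theoremN}

The theorem applies to individual representations of groups that are not of type I, and it contains \cite[Theorem 2.2]{chirv}. Its von Neumann-algebraic analogue is false (Example~\ref{ex:wstar}), so the argument has to differ from averaging over $\bG/\bH$.

The starting point is that a representation of $\bG$ sits inside the one induced from its restriction to $\bH$, provided we omit the Radon--Nikodym factor that makes induction unitary. The convolution algebra of $\bG$ is thereby realized as a {\it non-self-adjoint} subalgebra of a $C^*$-algebra Morita equivalent to a quotient of $C^*(\bH)$. What is needed, then, is a permanence property of a new kind (Corollary~\ref{cor:subq}).

\begin{theoremN}
  Let $\cD$ be a subalgebra, not necessarily self-adjoint, of a separable $C^*$-algebra $B$. Let $\cD\to C$ be a bounded homomorphism into a $C^*$-algebra, whose range contains a dense $*$-subalgebra of $C$. Then $\ell(C)\le \ell(B)$. \qed
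\end{theoremN}

This in turn comes from an inequality between singular values (Theorem~\ref{th:maj}). We state here the form it takes for groups (Corollary~\ref{cor:maj}), writing $\|T\|_{(m)}$ for the sum of the $m$ largest singular values of $T$ and $I_\sigma$ for the representation induced from $\sigma$ without normalization.

\begin{theoremN}
  For $\bH\le\bG$ as above and an irreducible unitary representation $u$ of $\bG$, there is a probability measure $\nu$ on $\Prim C^*(\bH)$ such that
  \begin{equation*}
    \|u(f^**f)\|_{(m)}\le\int\|I_\sigma(f^**f)\|_{(m)}\dd\nu(\ker\sigma)
  \end{equation*}
  for all $f\in C_c(\bG)$ and all $m\ge 1$. \qed
\end{theoremN}

Several classical ideas enter the proof. Controlling irreducible representations by non-unitarily induced ones goes back to Harish-Chandra \cite{hc}. Using alternating polynomials to bound dimensions is a method of Kaplansky and Godement \cite{god}. Exact polynomial identities are not available here, and we replace them with growth rates, in the spirit of Aupetit's subharmonic methods in spectral theory \cite{aup}. The measure $\nu$ is a noncommutative version of the Jensen measures of Bishop \cite{bish}.

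\section{Preliminaries}\label{se:prel}

Locally compact groups are second-countable, and the $C^*$-algebras denoted by $A$ and $B$ are separable. Ideals are closed and two-sided, and irreducible representations are non-zero. A $C^*$-algebra is {\it liminal} if it acts by compact operators in all of its irreducible representations.

\begin{definition}\label{def:len}
  A {\it liminal series} of ordinal length $\beta$ in a $C^*$-algebra $B$ is an increasing family $(J_\gamma)_{\gamma\le\beta}$ of ideals such that
  \begin{itemize}
  \item $J_0=0$ and $J_\beta=B$;
  \item $J_\gamma=\overline{\bigcup_{\delta<\gamma}J_\delta}$ for limit ordinals $\gamma$;
  \item each $J_{\gamma+1}/J_\gamma$ is liminal (possibly zero).
  \end{itemize}
  We write $\ell(B)$ for the least such $\beta$. If there is none we set $\ell(B)=\infty$, regarded as larger than every ordinal.
\end{definition}

A separable $C^*$-algebra is of type I precisely when it has a liminal series \cite[\S 4.3 and Theorem 9.1]{dix}. The length $\ell$ does not increase upon passing to a quotient. It is also invariant under Morita equivalence, since an equivalence identifies ideal lattices so that corresponding subquotients are again Morita equivalent, and it preserves liminality \cite[\S 3.3 and \S 5.5]{rw}.

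We will use two facts about a separable $B$: the space $\Prim(B)$ is second-countable, and proper prime ideals are primitive \cite[\S 4.3]{ped}. For each $P\in\Prim(B)$ we fix an irreducible representation $\sigma_P$ with kernel $P$.

For a bounded operator $T$ on a Hilbert space, set
\begin{equation*}
  s_i(T):=\inf\{\|T-R\|\ :\ \operatorname{rank}R<i\},\qquad \|T\|_{(m)}:=s_1(T)+\cdots+s_m(T),
\end{equation*}
and let $\|T\|_{\ess}$ be the distance from $T$ to the compact operators. The following facts are standard \cite[Chapters I and II]{gohk}.
\begin{enumerate}[(S1)]
\item The $s_i(T)$ decrease to $\|T\|_{\ess}$, and hence so does $\|T\|_{(m)}/m$. Also, $|s_i(T)-s_i(T')|\le\|T-T'\|$.
\item For $t\ge0$, we have $s_i(T)>t$ if and only if $(|T|-t)_+$ has rank at least $i$.
\item If $\rho>\|T\|_{\ess}$, the spectrum of $T$ has finitely many points of modulus $>\rho$, and their Riesz projections have finite rank.
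\item (Weyl's inequality.) If $\lambda_1,\dots,\lambda_j$ are the eigenvalues of $T$ on a $j$-dimensional invariant subspace, then $|\lambda_1|+\cdots+|\lambda_j|\le\|T\|_{(j)}$.
\end{enumerate}
For positive $c\in B$, the irreducible representations in which $c$ has rank at least $i$ form an open subset of the spectrum (apply \cite[Proposition 3.6.3]{dix} to $\overline{cBc}$). By (S2), the function $P\mapsto s_i(\sigma_P(b))$ is therefore lower semicontinuous on $\Prim(B)$ for each $b\in B$, and does not depend on the choice of the $\sigma_P$.

\section{Dominated representations}\label{se:dom}

Throughout this section $\cA$ is a complex $*$-algebra and $\iota:\cA\to B$ is an algebra homomorphism into a separable $C^*$-algebra. We do {\it not} assume that $\iota$ preserves adjoints. For an ideal $I\subseteq B$ put
\begin{equation*}
  |h|_I:=\max\big(\|\iota(h)+I\|,\ \|\iota(h^*)+I\|\big),\qquad |h|:=|h|_{0}\qquad (h\in\cA).
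\end{equation*}
These are submultiplicative seminorms satisfying $|h^*|_I=|h|_I$.

\begin{definition}\label{def:dom}
  A $*$-homomorphism $\pi$ from $\cA$ into a $C^*$-algebra is {\it dominated by $\iota$} if there is a constant $c$ with $\|\pi(h)\|\le c|h|$ for all $h\in\cA$.
\end{definition}

One can then always take $c=1$, because $\|\pi(h)\|^{2n}=\|\pi((h^*h)^n)\|\le c|h|^{2n}$ for all $n$. The main technical result is the following.

\begin{theorem}\label{th:maj}
  Let $\pi:\cA\to\cB(\cH)$ be an irreducible $*$-representation dominated by $\iota$. There is a Borel probability measure $\nu$ on $\Prim(B)$ such that every self-adjoint $a\in\cA$ with $\pi(a)\ge0$ satisfies
  \begin{equation}\label{eq:maj}
    \|\pi(a)\|_{(m)}\le\int\|\sigma_P(\iota(a))\|_{(m)}\dd\nu(P)\quad\text{for all }m\ge1,
  \end{equation}
  and consequently
  \begin{equation}\label{eq:ess}
    \|\pi(a)\|_{\ess}\le\int\|\sigma_P(\iota(a))\|_{\ess}\dd\nu(P).
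  \end{equation}
\end{theorem}

Both $\pi$ and $\iota$ extend to the separated completion of $(\cA,|\cdot|)$. Until the theorem is proved we therefore assume that $\cA$ is a Banach $*$-algebra with norm $|\cdot|$, and that $\pi$ is as in the statement. Note that $\pi(\cA)$ is strongly dense in $\cB(\cH)$.

\subsection{Jensen measures}

\begin{proposition}\label{pr:jensen}
  There is a Borel probability measure $\nu$ on $\Prim(B)$ such that
  \begin{equation}\label{eq:jensen}
    \log\|\pi(h)\|\le\int\log|h|_P\dd\nu(P)\quad\text{for all }h\in\cA.
  \end{equation}
\end{proposition}
\begin{proof}
  Let $X$ be the set of all ideals of $B$, with the weakest topology making the functions $I\mapsto\|b+I\|$ continuous. It is compact and metrizable, being the space of $C^*$-seminorms on $B$. Call a probability measure on $X$ {\it Jensen} if it satisfies \eqref{eq:jensen}, with the integral taken over $X$. By domination, the point mass at the zero ideal is Jensen. We will find a Jensen measure carried by $\Prim(B)$.

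  {\bf Step (1): A convex cone.} Let $\cU$ be the set of $w\in C(X,\bR)$ for which there are $h\in\cA$ and $r>0$ with
  \begin{equation}\label{eq:cone}
    \|\pi(h)\|=1\quad\text{and}\quad |h|_I<e^{rw(I)}\ \text{ for all }I\in X.
  \end{equation}
  A probability measure is Jensen if and only if it is non-negative on $\cU$. One implication is clear. For the other, given $h$ with $\|\pi(h)\|=1$, take $w(I)=\log(|h|_I+\varepsilon)$ and let $\varepsilon\downarrow 0$.

  The set $\cU$ is stable under multiplication by positive scalars, and we claim that it is stable under addition. Let $w_1,w_2\in\cU$ satisfy \eqref{eq:cone} with $(h_1,r_1)$ and $(h_2,r_2)$. Replacing $(h_k,r_k)$ with $(h_k^*h_k,2r_k)$, we can assume that $\pi(h_k)\ge0$. By compactness there is $\delta>0$ with
  \begin{equation*}
    |h_k|_I\le e^{r_k(w_k(I)-\delta)}\quad\text{for all }I\in X,\ k=1,2.
  \end{equation*}
  Let $p_k\neq 0$ be the spectral projection of $\pi(h_k)$ for $[e^{-r_k\delta/2},1]$. By irreducibility there is $y\in\cA$ with $p_1\pi(y)p_2\ne0$. Put
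  \begin{equation*}
    h:=h_1^{n_1}\,y\,h_2^{n_2},\qquad n_k:=\lceil n/r_k\rceil.
  \end{equation*}
  With positive constants $c,c'$ independent of $n$ and $I$, we have
  \begin{equation*}
    \|\pi(h)\|\ge\|p_1\pi(h)p_2\|\ge c\,e^{-n\delta}\quad\text{and}\quad |h|_I\le c'\,e^{n(w_1(I)+w_2(I)-2\delta)}.
  \end{equation*}
  For large $n$, the element $h/\|\pi(h)\|$ and the number $r=n$ show that $w_1+w_2\in\cU$.

  {\bf Step (2): An extremal Jensen measure.} Let $(b_k)_{k\ge 1}$ be dense in the unit ball of $B$, and set
  \begin{equation*}
    \Phi(I):=\sum_k2^{-k}\|b_k+I\|.
  \end{equation*}
  This function is continuous on $X$, and $\Phi(I')<\Phi(I)$ whenever $I'\supsetneq I$. By Step (1) the Jensen measures form a weak$^*$-compact set, so we can choose one, $\nu$, that minimizes $\int\Phi\dd\nu$.

  {\bf Step (3): Splitting non-prime ideals.} Fix ideals $J_1,J_2$ and consider the Borel set
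  \begin{equation*}
    E(J_1,J_2):=\{I\in X\ :\ J_1\not\subseteq I,\ J_2\not\subseteq I,\ J_1\cap J_2\subseteq I\}.
  \end{equation*}
  We show that it is $\nu$-null. For $k=1,2$, put $I_k:=I+J_k$ if $I\in E(J_1,J_2)$ and $I_k:=I$ otherwise. The maps $I\mapsto I_k$ are Borel, since $\|b+I+J_k\|$ is the infimum of $\|b+j+I\|$ over a countable dense set of $j\in J_k$. By distributivity of the ideal lattice we have $I_1\cap I_2=I$, so
  \begin{equation}\label{eq:max}
    |h|_I=\max(|h|_{I_1},|h|_{I_2}).
  \end{equation}
  For $\theta\in L^\infty(\nu)$ with $0\le\theta\le1$, define a probability measure $\nu_\theta$ on $X$ by
  \begin{equation*}
    \int w\dd\nu_\theta:=\int\Big(\theta(I)w(I_1)+(1-\theta(I))w(I_2)\Big)\dd\nu(I).
  \end{equation*}
  These measures form a convex weak$^*$-compact set. If $w\in\cU$ satisfies \eqref{eq:cone} with $(h,r)$, then \eqref{eq:max} gives
  \begin{equation*}
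    \max_\theta\int w\dd\nu_\theta=\int\max\big(w(I_1),w(I_2)\big)\dd\nu(I)\ge\frac1r\int\log|h|_I\dd\nu(I)\ge0.
  \end{equation*}
  It follows that a single $\nu_\theta$ is non-negative on all of $\cU$. Otherwise, we could separate the set of the $\nu_\theta$ from the dual cone of $\cU$. Since $\cU$ is a convex cone, the bipolar theorem would then produce $w\in\overline{\cU}$ with $\max_\theta\int w\dd\nu_\theta<0$, contradicting the last display.

  That $\nu_\theta$ is Jensen. On $E(J_1,J_2)$ both $I_1$ and $I_2$ strictly contain $I$, so the minimality of $\int\Phi\dd\nu$ forces $\nu(E(J_1,J_2))=0$.

  {\bf Step (4): Conclusion.} Let $J_1$ and $J_2$ range over the ideals corresponding to a countable base of $\Prim(B)$. The sets $E(J_1,J_2)$ then cover exactly the proper ideals that are not prime. The point $B\in X$ is null by \eqref{eq:jensen}, since $\pi\ne0$ and $|\cdot|_B=0$. Hence $\nu$ is carried by $\Prim(B)$. Open subsets of $\Prim(B)$ are relatively open in $X$, so $\nu$ defines a Borel measure on $\Prim(B)$.
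\end{proof}

\subsection{Alternating exponentials}

Fix $m\ge1$. For a tuple $y=(y_0,\dots,y_m)$ in a Banach algebra, the {\it Capelli polynomial}
\begin{equation*}
  c_y(x_1,\dots,x_m):=\sum_{\omega\in S_m}\sgn(\omega)\,y_0\,x_{\omega(1)}\,y_1\,x_{\omega(2)}\cdots y_{m-1}\,x_{\omega(m)}\,y_m
\end{equation*}
is multilinear and alternating in the $x_k$. For $T$ in the same algebra and $z\in\bC$ we set
\begin{equation*}
  \Gamma(z;T,y):=c_y\big(e^{zT},\,Te^{zT},\,\dots,\,T^{m-1}e^{zT}\big).
\end{equation*}
The exponentials are formed in the unitization, but $\Gamma(z;T,y)$ lies in the algebra itself. By the {\it growth rate} of a Banach-space-valued function $F$ we mean $\limsup_{t\to+\infty}t^{-1}\log\|F(t)\|$.

We need to bound the growth rate of $\Gamma$ from above for arbitrary operators, and from below for self-adjoint ones.

\begin{lemma}\label{le:upper}
  For bounded operators $T,y_0,\dots,y_m$ on a Hilbert space, the growth rate of $\Gamma(\,\cdot\,;T,y)$ is at most $\|T\|_{(m)}$.
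\end{lemma}
\begin{proof}
  Fix $\rho>\|T\|_{\ess}$. Let $e_\lambda$ be the Riesz projections of the spectral points $\lambda$ of modulus $>\rho$, as in (S3). Let $k_\lambda$ be their ranks, and put $e_0:=1-\sum_\lambda e_\lambda$. Decompose each argument $x_k=T^{k-1}e^{tT}$ of $c_y$ as $x_ke_0+\sum_\lambda x_ke_\lambda$, and expand by multilinearity.

  For fixed $\lambda$, the operators $x_ke_\lambda$ are polynomials in a single $k_\lambda\times k_\lambda$ matrix, so they span a space of dimension at most $k_\lambda$. Since $c_y$ is alternating, every term involving $e_\lambda$ more than $k_\lambda$ times vanishes.

  The growth rates of $x_ke_\lambda$ and $x_ke_0$ are at most $|\lambda|$ and $\rho$ respectively. A surviving term thus has growth rate at most
  \begin{equation*}
    |\lambda_1|+\cdots+|\lambda_j|+(m-j)\rho,
  \end{equation*}
  where $j\le m$ and each $\lambda$ is listed at most $k_\lambda$ times. Such a list is the list of eigenvalues of $T$ on some $j$-dimensional invariant subspace. By (S4) and (S1), the rate is at most $\|T\|_{(m)}+m(\rho-\|T\|_{\ess})$. Now let $\rho\downarrow\|T\|_{\ess}$.
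\end{proof}

\begin{lemma}\label{le:lower}
  Let $T\in\cB(\cH)$ be self-adjoint and let $\cC\subseteq\cB(\cH)$ be a strongly dense $*$-subalgebra. Suppose that $\Gamma(\,\cdot\,;T,y)$ has growth rate at most $\kappa\in\bR$ for all $y\in\cC^{m+1}$. Then any $m$ distinct points of the spectrum of $T$ have sum at most $\kappa$.
\end{lemma}
\begin{proof}
  Fix $\kappa'>\kappa$ and $y\in\cC^{m+1}$. The function $F(z):=e^{-\kappa'z}\Gamma(z;T,y)$ is entire of exponential type, and it is bounded on the positive real axis. For imaginary $z$ the operator $e^{zT}$ is unitary, so on the imaginary axis
  \begin{equation*}
    \|F(z)\|\le c_0\prod_{i}\|y_i\|,
  \end{equation*}
  where $c_0$ depends only on $m$ and $\|T\|$.

  By the Phragm\'en--Lindel\"of principle $F$ is bounded in the first and fourth quadrants. It is therefore bounded in the right half-plane, and hence bounded there by its supremum on the imaginary axis. Thus
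  \begin{equation}\label{eq:unif}
    \|\Gamma(t;T,y)\|\le c_0\,e^{\kappa't}\prod_i\|y_i\|\quad\text{for all }t\ge0.
  \end{equation}
  The right-hand side involves only the operator norms of the $y_i$. By the Kaplansky density theorem, \eqref{eq:unif} extends to all $y\in\cB(\cH)^{m+1}$.

  Let $\lambda_1<\cdots<\lambda_m$ be points of the spectrum of $T$, and take $\varepsilon>0$ so small that the intervals $[\lambda_i-\varepsilon,\lambda_i+\varepsilon]$ are disjoint. Choose a unit vector $\xi_i$ whose spectral measure $\mu_i$ is carried by the $i$th interval. Set $y_0=y_m=1$, and $y_i=\langle\,\cdot\,,\xi_{i+1}\rangle\xi_i$ for $0<i<m$. By the Vandermonde formula,
  \begin{align*}
    \langle\Gamma(t;T,y)\xi_m,\xi_1\rangle
    &=\det\big(\langle T^{k-1}e^{tT}\xi_i,\xi_i\rangle\big)_{i,k=1}^m\\
    &=\int e^{t(r_1+\cdots+r_m)}\prod_{i<j}(r_j-r_i)\dd\mu_1(r_1)\cdots\mathrm{d}\mu_m(r_m)\\
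    &\ge c\,e^{t(\lambda_1+\cdots+\lambda_m-m\varepsilon)}
  \end{align*}
  for some $c>0$. Comparison with \eqref{eq:unif} gives $\sum_i\lambda_i-m\varepsilon\le\kappa'$. Let $\varepsilon\downarrow0$ and $\kappa'\downarrow\kappa$.
\end{proof}

Lemma~\ref{le:lower} does not see multiplicities. We remove them by a perturbation.

\begin{lemma}\label{le:split}
  Let $a\in\cA$ be self-adjoint with $\pi(a)\ge0$, let $m\le\dim\cH$, and let $\varepsilon>0$. There is a self-adjoint $a'\in\cA$ with $|a'-a|<\varepsilon$ such that the spectrum of $\pi(a')$ contains $m$ distinct points whose sum is at least $\|\pi(a)\|_{(m)}-m\varepsilon$.
\end{lemma}
\begin{proof}
  For each value $s$ in the list $s_1(\pi(a)),\dots,s_m(\pi(a))$, let $k_s$ be the number of times it occurs. Choose disjoint open intervals $\Omega_s\ni s$ of length less than $\varepsilon$. By (S2), the spectral subspace of $\pi(a)$ for $\Omega_s$ has dimension at least $k_s$. This remains true for all $\pi(a')$ with $a'$ in an open ball of self-adjoint elements around $a$, whose radius we take to be less than $\varepsilon$. Choose $a'$ in that ball so as to maximize
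  \begin{equation}\label{eq:count}
    \sum_s\min\Big(k_s,\ \#\big(\Omega_s\cap\operatorname{spec}\pi(a')\big)\Big).
  \end{equation}
  It suffices to show that each $\Omega_s$ then contains at least $k_s$ spectral points.

  If one of them does not, it contains an isolated eigenvalue $\lambda$ of $T:=\pi(a')$ whose spectral projection $p$ has rank at least $2$. By irreducibility there is a self-adjoint $y\in\cA$ such that $Y:=\pi(y)$ satisfies $pYp\notin\bC p$. Fix a small interval around $\lambda$, and let $p_\eta$ be the spectral projection of $T+\eta Y$ for that interval. Then $p_\eta\to p$ in norm as $\eta\to0$.

  Suppose that, for some $\eta\ne0$, the interval contains only one spectral point $\lambda_\eta$ of $T+\eta Y$. Multiplying $(T+\eta Y)p_\eta=\lambda_\eta p_\eta$ by $p$ on both sides gives
  \begin{equation*}
    pYp_\eta p\in\bC\,pp_\eta p.
  \end{equation*}
  This cannot happen along a sequence $\eta\to0$, because $pYp\notin\bC p$. So $\lambda$ splits into at least two points for all small $\eta\ne0$. Each of the other spectral points counted in \eqref{eq:count} persists under small perturbations. Hence $a'+\eta y$ gives a larger value of \eqref{eq:count}, a contradiction.
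\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:maj}]
  Take $\nu$ as in Proposition~\ref{pr:jensen}, and for self-adjoint $a\in\cA$ write
  \begin{equation*}
    \kappa_m(a):=\int\|\sigma_P(\iota(a))\|_{(m)}\dd\nu(P).
  \end{equation*}
  For $y\in\cA^{m+1}$ and real $t$, put $h_t:=\Gamma(t;a,y)\in\cA$. Its adjoint has the same form:
  \begin{equation*}
    h_t^*=\pm\Gamma\big(t;a,(y_m^*,\dots,y_0^*)\big).
  \end{equation*}
  Lemma~\ref{le:upper}, applied to $T=\sigma_P(\iota(a))$, therefore gives
  \begin{equation*}
    \limsup_{t\to+\infty}\frac1t\log|h_t|_P\le\|\sigma_P(\iota(a))\|_{(m)}\quad\text{for all }P\in\Prim(B).
  \end{equation*}
  The functions $t^{-1}\log|h_t|_P$ are bounded above uniformly in $P$ and $t\ge1$. By \eqref{eq:jensen} and Fatou's lemma, the growth rate of $\pi(h_t)=\Gamma(t;\pi(a),\pi(y))$ is at most $\kappa_m(a)$. Lemma~\ref{le:lower} now shows that any $m$ distinct spectral points of $\pi(a)$ have sum at most $\kappa_m(a)$.

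  Assume that $\pi(a)\ge0$ and $m\le\dim\cH$, and apply this conclusion to the element $a'$ of Lemma~\ref{le:split}. Using (S1), we obtain
  \begin{equation*}
    \|\pi(a)\|_{(m)}-m\varepsilon\le\kappa_m(a')\le\kappa_m(a)+m\varepsilon.
  \end{equation*}
  This proves \eqref{eq:maj} for $m\le\dim\cH$. For larger $m$ the left-hand side of \eqref{eq:maj} is constant, while the right-hand side does not decrease. Finally, dividing \eqref{eq:maj} by $m$ and letting $m\to\infty$ gives \eqref{eq:ess}, by (S1) and dominated convergence.
\end{proof}

\subsection{Transferring liminal series}

From now on $\cA$ need not be complete.

\begin{theorem}\label{th:len}
  Let $\pi:\cA\to C$ be a $*$-homomorphism with dense range in a $C^*$-algebra $C$. If $\pi$ is dominated by $\iota:\cA\to B$, then $\ell(C)\le\ell(B)$.
\end{theorem}
\begin{proof}
  For an ideal $J\subseteq B$, call a $*$-homomorphism $\varphi$ from $C$ into a $C^*$-algebra {\it $J$-dominated} if
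  \begin{equation*}
    \|\varphi(\pi(h))\|\le|h|_J\quad\text{for all }h\in\cA.
  \end{equation*}
  Let $J^\flat\subseteq C$ be the intersection of the kernels of all such $\varphi$. The norm modulo an intersection of ideals is the supremum of the quotient norms, so $C\to C/J^\flat$ is itself $J$-dominated. Consequently, $\varphi$ is $J$-dominated if and only if it annihilates $J^\flat$.

  We show that $J\mapsto J^\flat$ turns a liminal series of $B$ into one of $C$. The map is increasing. We have $0^\flat=0$ by domination, and $B^\flat=C$ by the density of $\pi(\cA)$.

  {\bf Limit ordinals.} If $J$ is the closure of an increasing union of ideals $J_\delta$, then $|h|_J=\inf_\delta|h|_{J_\delta}$. So $\varphi$ is $J$-dominated precisely when it is $J_\delta$-dominated for all $\delta$. This means that $J^\flat=\overline{\bigcup_\delta J_\delta^\flat}$.

  {\bf Successor ordinals.} Let $J\subseteq K$ be ideals of $B$ with $K/J$ liminal, and let $\varphi$ be an irreducible representation of $C$ annihilating $J^\flat$. Then $\varphi\circ\pi$ is an irreducible $*$-representation of $\cA$, dominated by the composition $\cA\to B\to B/J$.

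  An irreducible representation $\sigma$ of $B/J$ is either zero or irreducible on $K/J$, so it maps $K/J$ to compact operators. Hence $\|\sigma(b+J)\|_{\ess}\le\|b+K\|$ for all $b\in B$. Applying \eqref{eq:ess} over $B/J$ to $a=h^*h$, we get
  \begin{equation*}
    \|\varphi(\pi(h))\|_{\ess}^2=\|\varphi(\pi(h^*h))\|_{\ess}\le\|\iota(h^*h)+K\|\le|h|_K^2.
  \end{equation*}
  In other words, the composition of $\varphi$ with the quotient map onto the Calkin algebra is $K$-dominated. It therefore annihilates $K^\flat$, so $\varphi(K^\flat)$ consists of compact operators. Every irreducible representation of $K^\flat/J^\flat$ extends to such a $\varphi$, and thus $K^\flat/J^\flat$ is liminal.
\end{proof}

\begin{corollary}\label{cor:subq}
  Let $\cD$ be a subalgebra of a separable $C^*$-algebra $B$, and let $\theta:\cD\to C$ be a bounded homomorphism into a $C^*$-algebra. If $\theta(\cD)$ contains a dense $*$-subalgebra of $C$, then $\ell(C)\le\ell(B)$.
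\end{corollary}
\begin{proof}
  Consider the subalgebra
  \begin{equation*}
    \cA:=\{(d,e^*)\in B\oplus B\ :\ d,e\in\cD,\ \theta(e)=\theta(d)^*\},
  \end{equation*}
  with the involution $(d,e^*)\mapsto(e,d^*)$. The map $\pi(d,e^*):=\theta(d)$ is a $*$-homomorphism, and its range $\theta(\cD)\cap\theta(\cD)^*$ is dense in $C$. It is dominated by $\iota(d,e^*):=d$, so Theorem~\ref{th:len} applies.
\end{proof}

\begin{remark}
  Neither of the two hypotheses on $\pi$ in Theorem~\ref{th:len} can be dropped.
  \begin{itemize}
  \item Injectivity of $\iota$ is no substitute for domination. The free non-unital $*$-algebra on two self-adjoint generators embeds in the liminal $c_0$-sum $\bigoplus_nM_n$, through generic pairs of matrices with norms tending to $0$. Yet it has dense images in $C^*$-algebras that are not of type I.
  \item It matters that $\pi$ preserves adjoints. By von Neumann's inequality, every contraction defines a contractive representation of the polynomial subalgebra of $C(\bT)$. The $C^*$-algebra generated by a contraction need not be of type I.
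  \end{itemize}
\end{remark}

\section{Cocompact embeddings}\label{se:coco}

\subsection{Positive results}

Let $\bG$ act continuously on $A$ via $\alpha$, and let $(\pi,u)$ be a covariant representation on $\cH$. For a closed subgroup $\bH\le\bG$, denote by
\begin{equation*}
  C^*_{\pi,u}(A,\bH):=(\pi\rtimes u|_{\bH})(A\rtimes_\alpha\bH)\subseteq\cB(\cH)
\end{equation*}
the image of the full crossed product.

\begin{theorem}\label{th:main}
  Let $\bH\le\bG$ be a closed cocompact subgroup of a second-countable locally compact group. For every action of $\bG$ on a separable $C^*$-algebra $A$ and every covariant representation $(\pi,u)$,
  \begin{equation*}
    \ell\big(C^*_{\pi,u}(A,\bG)\big)\le\ell\big(C^*_{\pi,u}(A,\bH)\big).
  \end{equation*}
  In particular, if $C^*_{\pi,u}(A,\bH)$ is liminal or postliminal, then so, respectively, is $C^*_{\pi,u}(A,\bG)$.
\end{theorem}
\begin{proof}
  The compact space $Y:=\bG/\bH$ carries a quasi-invariant probability measure $\mu$ whose Radon--Nikodym derivative
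  \begin{equation*}
    \rho(g,y):=\frac{\mathrm{d}g_*\mu}{\mathrm{d}\mu}(y)
  \end{equation*}
  is positive and continuous on $\bG\times Y$ \cite[\S 2.6]{fol}. It satisfies the cocycle identity
  \begin{equation*}
    \rho(gg',y)=\rho(g,y)\,\rho(g',g^{-1}y).
  \end{equation*}

  {\bf Step (1): The algebra $B$.} Let $\bG$ act diagonally on $C(Y,A)=C(Y)\otimes A$. Define a covariant representation $(\Pi,U)$ on $L^2(Y,\mu;\cH)$ by
  \begin{equation*}
    (\Pi(F)\xi)(y):=\pi(F(y))\xi(y),\qquad (U_g\xi)(y):=\rho(g,y)^{1/2}\,u_g\,\xi(g^{-1}y),
  \end{equation*}
  and set
  \begin{equation*}
    B:=(\Pi\rtimes U)\big(C(Y,A)\rtimes\bG\big).
  \end{equation*}
  By Green's imprimitivity theorem, $C(Y,A)\rtimes\bG$ is Morita equivalent to $A\rtimes\bH$ (\cite{green}, \cite[Theorem 4.22]{wil}).

  Under that equivalence $\pi\rtimes u|_{\bH}$ corresponds to $\Pi\rtimes U$. Indeed, the induced representation acts on functions $\zeta:\bG\to\cH$ with $\zeta(gh)=u_h^{-1}\zeta(g)$ for $h\in\bH$, and the unitary
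  \begin{equation*}
    \zeta\longmapsto\big(g\bH\mapsto u_g\zeta(g)\big)
  \end{equation*}
  carries it to $(\Pi,U)$. Quotients by corresponding ideals are Morita equivalent, so
  \begin{equation}\label{eq:mor}
    \ell(B)=\ell\big(C^*_{\pi,u}(A,\bH)\big).
  \end{equation}

  {\bf Step (2): The homomorphism $\iota$.} Let $\cA:=C_c(\bG,A)$ be the convolution $*$-algebra of the action. For $f\in\cA$ set
  \begin{equation*}
    \widetilde f(g)(y):=\rho(g,y)^{-1/2}f(g).
  \end{equation*}
  Because $Y$ is compact, $\widetilde f$ belongs to $C_c(\bG,C(Y,A))$. The cocycle identity shows that $f\mapsto\widetilde f$ is multiplicative. We thus have an algebra homomorphism
  \begin{equation*}
    \iota:\cA\to B,\qquad\iota(f):=(\Pi\rtimes U)(\widetilde f\,),
  \end{equation*}
  which in general does not preserve adjoints. Explicitly,
  \begin{equation*}
    (\iota(f)\xi)(y)=\int_{\bG}\pi(f(g))\,u_g\,\xi(g^{-1}y)\dd g.
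  \end{equation*}

  {\bf Step (3): Domination.} The constant functions form an isometric copy of $\cH$ in $L^2(Y,\mu;\cH)$. By the last formula, $\iota(f)$ leaves this copy invariant and acts on it as $(\pi\rtimes u)(f)$. Hence
  \begin{equation*}
    \|(\pi\rtimes u)(f)\|\le\|\iota(f)\|\quad\text{for all }f\in\cA.
  \end{equation*}
  Theorem~\ref{th:len} gives $\ell\big(C^*_{\pi,u}(A,\bG)\big)\le\ell(B)$, and \eqref{eq:mor} finishes the proof.
\end{proof}

Taking $A=\bC$ and a representation $u$ that is faithful on $C^*(\bG)$, we obtain Kallman's conjecture.

\begin{corollary}\label{cor:kal}
  For a closed cocompact subgroup $\bH\le\bG$ of a second-countable locally compact group,
  \begin{equation*}
    \ell(C^*(\bG))\le\ell(C^*(\bH)).
  \end{equation*}
  In particular, $\bG$ is of type I if $\bH$ is, and $C^*(\bG)$ is liminal if $C^*(\bH)$ is. \qed
\end{corollary}

Next, let $\bN\trianglelefteq\bG$ be a closed normal subgroup, and let $(\alpha,\tau)$ be an $\bN$-twisted action of $\bG$ on $A$ in the sense of \cite{green}. The twisted crossed product $A\rtimes_{\alpha,\tau}\bG$ is universal for the covariant representations with $\pi(\tau(n))=u_n$ for all $n\in\bN$.

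\begin{corollary}\label{cor:tw}
  If $\bN\le\bH\le\bG$ with $\bH$ closed and cocompact, then
  \begin{equation*}
    \ell(A\rtimes_{\alpha,\tau}\bG)\le\ell(A\rtimes_{\alpha,\tau}\bH).
  \end{equation*}
\end{corollary}
\begin{proof}
  Apply Theorem~\ref{th:main} to a covariant representation that is faithful on $A\rtimes_{\alpha,\tau}\bG$. Its restriction to $(A,\bH)$ again respects the twist, so $C^*_{\pi,u}(A,\bH)$ is a quotient of $A\rtimes_{\alpha,\tau}\bH$.
\end{proof}

Since $A\rtimes_{\alpha,\tau}\bN\cong A$, the case $\bH=\bN$ recovers \cite[Theorem 2.2]{chirv}.

Theorem~\ref{th:maj} also gives information about individual operators. For a unitary representation $\sigma$ of $\bH$, consider the Hilbert space of measurable functions $\zeta:\bG\to\cH_\sigma$ with
\begin{equation*}
  \zeta(gh)=\sigma(h)^{-1}\zeta(g)\quad\text{and}\quad\int_Y\|\zeta\|^2\dd\mu<\infty.
\end{equation*}
Let $I_\sigma$ be the representation of $\bG$ on this space by left translation. It acts by bounded operators, which are in general not unitary.

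\begin{corollary}\label{cor:maj}
  Let $\bH\le\bG$ be closed and cocompact, and let $u$ be an irreducible unitary representation of $\bG$. There is a probability measure $\nu$ on $\Prim C^*(\bH)$, carried by the kernels of the irreducible representations weakly contained in $u|_{\bH}$, such that
  \begin{equation*}
    \|u(f^**f)\|_{(m)}\le\int\|I_{\sigma_P}(f^**f)\|_{(m)}\dd\nu(P)
  \end{equation*}
  for all $f\in C_c(\bG)$ and $m\ge1$.
\end{corollary}
\begin{proof}
  Take $A=\bC$ in the proof of Theorem~\ref{th:main}. The irreducible representations of $B$ are those induced from the irreducible representations $\sigma$ of $\bH$ weakly contained in $u|_{\bH}$. In the one induced from $\sigma$, the element $\iota(f)$ acts as $I_\sigma(f)$. Now apply \eqref{eq:maj}.
\end{proof}

\begin{remark}
  If $\bG$ acts on a locally compact group $\bM$ and $\bH\le\bG$ is closed and cocompact, then $\bM\rtimes\bH$ is cocompact in $\bM\rtimes\bG$. By Corollary~\ref{cor:kal}, the properties of being type-I-preserving and linearly type-I-preserving \cite[Definitions 3.1 and 3.2]{chirv} therefore lift from $\bH$ to $\bG$. This is stated in \cite[Lemma 3.6 (1)]{chirv}, where the argument given covers normal $\bH$.
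\end{remark}

\subsection{Examples and counterexamples}

Corollary~\ref{cor:kal} reduces several classical type-I theorems to statements about solvable groups.

\begin{examples}
  \leavevmode
  \begin{itemize}
  \item Let $\bG=KAN$ be an Iwasawa decomposition of a connected semisimple Lie group with finite center. The cocompact subgroup $AN$ is exponential solvable, hence of type I \cite{tak}. We recover Harish-Chandra's theorem \cite{hc} that $\bG$ is of type I, with no analysis of $K$-types.
  \item Let $\mathbf G$ be a connected reductive group over a non-archimedean local field $k$. Let $\mathbf U$ be the unipotent radical of a minimal parabolic subgroup, and $\mathbf S$ a maximal split torus of that parabolic. Then $\mathbf U(k)\rtimes\mathbf S(k)$ is cocompact in $\mathbf G(k)$. The type-I property of $\mathbf G(k)$, due to Bernstein \cite{bern}, thus follows from that of this solvable group. See \cite{be} for general algebraic groups in characteristic zero.
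  \item For $d\ge2$, let $\bH:=(\bZ/d)((t))\rtimes\bZ$, with $\bZ$ acting by multiplication by powers of $t$. This group acts faithfully, properly and vertex-transitively on the $(d+1)$-regular tree $T$, so it is closed and cocompact in $\mathrm{Aut}(T)$. The action of $\bZ$ on the non-trivial characters of $(\bZ/d)((t))$ is free and proper, whence $\ell(C^*(\bH))\le2$. Consequently, every closed group $\bH\le\bG\le\mathrm{Aut}(T)$ satisfies $\ell(C^*(\bG))\le2$ and is of type I. For $\mathrm{Aut}(T)$ itself the type-I property is due to Olshanskii \cite{ol}; see \cite{hm} for the general type-I conjecture on trees.
  \end{itemize}
\end{examples}

The converse of Corollary~\ref{cor:kal} fails, as cocompact lattices in non-compact simple Lie groups show \cite[Example 2.4]{chirv}.

When $\bG/\bH$ has an invariant probability measure, a representation generates a type-I {\it von Neumann} algebra whenever its restriction to $\bH$ does: averaging over $\bG/\bH$ gives a normal conditional expectation between the two commutants. We end by showing that Theorem~\ref{th:main} has no such version.

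\begin{example}\label{ex:wstar}
  Let $\bG:=SL(2,\bR)$, let $\bH$ be its cocompact subgroup of upper triangular matrices, and let $\bU\cong\bR$ be the unipotent radical of $\bH$. Make $\bU$ act on $\bT^2$ through an irrational linear flow, and form the induced $\bG$-space
  \begin{equation*}
    Z:=\bG\times_{\bU}\bT^2
  \end{equation*}
  with its natural invariant measure. Take $A=C_0(Z)$, and let $(\pi,u)$ be the regular covariant representation on $L^2(\bG\times Z)$. It generates the von Neumann algebra
  \begin{equation*}
    L^\infty(Z)\rtimes\bG\cong\big(L^\infty(\bT^2)\rtimes\bR\big)\,\overline\otimes\,\cB\big(L^2(\bG/\bU)\big).
  \end{equation*}
  This is a factor of type II, since the flow is free, ergodic, measure-preserving and not essentially transitive.

  On the other hand, $\bH$ acts simply transitively on a conull open subset of $\bG/\bU\cong\bR^2\setminus\{0\}$. So $Z$ is isomorphic to $\bH\times\bT^2$ as a measured $\bH$-space, and the restriction of $(\pi,u)$ to $(A,\bH)$ generates the type-I algebra
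  \begin{equation*}
    L^\infty(Z)\rtimes\bH\cong\cB\big(L^2(\bH)\big)\,\overline\otimes\,L^\infty(\bT^2).
  \end{equation*}
  The irrational flow shows up in the $\bH$-action only over the horizontal axis of $\bR^2$. That null set is seen by $C^*_{\pi,u}(A,\bH)$, but not by its weak closure.
\end{example}

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{aup} B. Aupetit, {\it A primer on spectral theory}, Universitext, Springer, 1991.

\bibitem{bdh} B. Bekka and P. de la Harpe, {\it Unitary representations of groups, duals, and characters}, Math. Surveys Monogr. 250, Amer. Math. Soc., 2020.

\bibitem{be} B. Bekka and S. Echterhoff, On unitary representations of algebraic groups over local fields, {\it Represent. Theory} 25 (2021), 508--526.

\bibitem{bern} I. N. Bernstein, All reductive $p$-adic groups are tame, {\it Funct. Anal. Appl.} 8 (1974), 91--93.

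\bibitem{bish} E. Bishop, Holomorphic completions, analytic continuation, and the interpolation of semi-norms, {\it Ann. of Math.} (2) 78 (1963), 468--500.

\bibitem{ckm} P.-E. Caprace, M. Kalantar and N. Monod, A type I conjecture and boundary representations of hyperbolic groups, arXiv:2110.00190.

\bibitem{chirv} A. Chirvasitu, Type-I permanence, arXiv:2112.10283.

\bibitem{dix} J. Dixmier, {\it $C^*$-algebras}, North-Holland, 1977.

\bibitem{fol} G. B. Folland, {\it A course in abstract harmonic analysis}, 2nd ed., CRC Press, 2016.

\bibitem{god} R. Godement, A theory of spherical functions. I, {\it Trans. Amer. Math. Soc.} 73 (1952), 496--556.

\bibitem{gohk} I. C. Gohberg and M. G. Krein, {\it Introduction to the theory of linear nonselfadjoint operators}, Transl. Math. Monogr. 18, Amer. Math. Soc., 1969.

\bibitem{gk} E. C. Gootman and R. R. Kallman, The left regular representation of a $p$-adic algebraic group is type I, in {\it Studies in algebra and number theory}, Academic Press, 1979, 273--284.

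\bibitem{green} P. Green, The local structure of twisted covariance algebras, {\it Acta Math.} 140 (1978), 191--250.

\bibitem{hc} Harish-Chandra, Representations of semisimple Lie groups I and II, {\it Trans. Amer. Math. Soc.} 75 (1953), 185--243, and 76 (1954), 26--65.

\bibitem{hm} C. Houdayer and B. Morando, The type I conjecture for locally compact groups acting on trees, arXiv:2611.34793.

\bibitem{kal1} R. R. Kallman, A theorem on the restriction of type I representations of a group to certain of its subgroups, {\it Proc. Amer. Math. Soc.} 40 (1973), 291--296.

\bibitem{kal2} R. R. Kallman, Certain topological groups are type I. II, {\it Advances in Math.} 10 (1973), 221--255.

\bibitem{ol} G. I. Olshanskii, Classification of irreducible representations of groups of automorphisms of Bruhat--Tits trees, {\it Funct. Anal. Appl.} 11 (1977), 26--34.

\bibitem{ped} G. K. Pedersen, {\it $C^*$-algebras and their automorphism groups}, Academic Press, 1979.

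\bibitem{rw} I. Raeburn and D. P. Williams, {\it Morita equivalence and continuous-trace $C^*$-algebras}, Math. Surveys Monogr. 60, Amer. Math. Soc., 1998.

\bibitem{tak} O. Takenouchi, Sur la facteur-repr\'esentation d'un groupe de Lie r\'esoluble de type (E), {\it Math. J. Okayama Univ.} 7 (1957), 151--161.

\bibitem{wil} D. P. Williams, {\it Crossed products of $C^*$-algebras}, Math. Surveys Monogr. 134, Amer. Math. Soc., 2007.

\end{thebibliography}

\end{document}
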